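\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
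\numberwithin{equation}{section}

\begin{document}

\title{Cup products of cyclotomic units and Greenberg's pseudo-nullity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Greenberg conjectured that the unramified Iwasawa module over the compositum of all $\zp$-extensions of a number field is pseudo-null. For $p \ge 5$ and every cyclotomic field that contains $\mu_p$ and has one prime over $p$, we deduce this from two statements about the cyclotomic $\zp$-extension alone: the plus part of its Iwasawa module is finite, and the $p$-adic zeta function has no triple zero. No condition is placed on the class number.
\end{abstract}

\section{Introduction}

\subsection{Overview}

For a number field $F$, let $\tilde{F}$ be the compositum of its $\zp$-extensions. This paper relates two conjectures of Greenberg:
\begin{itemize}
\item the unramified Iwasawa module over the cyclotomic $\zp$-extension of a totally real field is finite \cite{gr76}, and
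\item for every $F$, the unramified Iwasawa module $X(\tilde{F})$ is pseudo-null over $\zp\ps{\Gal(\tilde{F}/F)}$ \cite[Conjecture 3.5]{gr01}.
\end{itemize}

For $F = \Q(\mu_p)$, the second conjecture was proven by McCallum \cite{mcc} for certain $p$ at which the $p$-part of the class group has order $p$. Marshall \cite{mar} extended this to certain cyclic class groups and to the fields $\Q(\mu_{p^n})$. McCallum and Sharifi \cite{mcs} connected the problem with the nonvanishing of cup products of cyclotomic units, and Sharifi \cite{sh08} used the connection to settle it for $p < 1000$. All of these results concern primes that satisfy Vandiver's conjecture.

Pseudo-nullity was thus one of the first reasons to study these cup products. Sharifi's conjecture \cite{sh11} (see \cite{sh26} for a recent account) identifies them with modular symbols modulo an Eisenstein ideal. The identity $\xi' \Upsilon \circ \varpi = \xi'$ of Fukaya and Kato \cite{fk}, refined in \cite{sh22}, proves it up to torsion when the $p$-adic $L$-function $\xi$ has simple zeros. We return to the original application and prove the following (Theorem \ref{main}).

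\begin{thm}
Let $p \ge 5$ be a primitive root modulo $N \ge 1$, and set $K_n = \Q(\mu_{Np^n})$. Let $X$ be the unramified Iwasawa module over $K_{\infty} = \bigcup_n K_n$, and let $\Lambda = \zp\ps{\Gal(K_{\infty}/K_1)}$. Suppose that
\begin{enumerate}
\item[a.] $X^+$ is finite, and
\item[b.] $X[\frac{1}{p}]$ can be generated by two elements over $\Lambda[\frac{1}{p}]$.
\end{enumerate}
Then $X(\tilde{F})$ is pseudo-null for $F = K_n$ for all $n \ge 1$, and more generally for every number field $F$ with $K_n \subseteq F \subseteq \tilde{K}_n$.
\end{thm}

Condition a is Greenberg's first conjecture for $K_1^+$. Given it, the main conjecture shows that condition b holds if the Iwasawa series of the $p$-adic zeta function of $K_1^+$ has no zero of order three or more in the open unit disk. The theorem allows $p$ to divide the class number of $K_1^+$, the class group to be noncyclic, $p$ to divide $\varphi(N)$, and $\xi$ to have double zeros.

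The theorem falls short of the pseudo-nullity conjecture for cyclotomic fields. It is conditional, and it covers only those with one prime over $p$. Section \ref{test} explains what prevents us from removing each hypothesis. We do not prove Sharifi's conjecture here, nor do we use it.

\subsection{Detailed summary}

Let $Y$ be the second Iwasawa cohomology group of $\zp(2)$ over $K_{\infty}$, and let $\mc{U}$ be the group of norm compatible $p$-units. A homomorphism $t \colon G_{K_1} \to \zp$ gives a cup product map $\mc{U} \to Y$. If one of these maps has finite cokernel, then pseudo-nullity follows by a Bockstein argument of the kind used in \cite{mcs, sh08}. We find such a $t$ in three steps. Fix a nonzero Galois eigenfunctional $b$ on $Y$.

\subsubsection{Nonvanishing in the tower}

For a prime $\ell \equiv 1 \bmod Np^n$ and a cyclotomic $p$-unit $c$, the element $(\ell-1)\{\ell,c\}$ is a sum of Steinberg symbols of cyclotomic $p$-units (Proposition \ref{winding}). To see this, we specialize the Hecke relation for the toric cocycle of Sharifi and Venkatesh \cite{sv} along a curve on which it is singular. The model for this is Mazur's winding homomorphism \cite{maz}. The value of $b$ on this element is the product of two homomorphisms evaluated at a Frobenius element over $\ell$. One comes from the class group, and the other is a Kummer character. Condition a makes the second nonzero, so $b$ does not kill all cyclotomic symbols. No derivative of $\xi$ appears.

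\subsubsection{Descent to the first layer}

We need a nonzero cup product with a character of $G_{K_1}$. Without Vandiver's conjecture, we have no control on the power of $p$ that divides the values just found. We therefore divide the symbols by their greatest common divisor and reduce modulo a uniformizer. An analogue of Hida's control theorem shows that the result is nonzero at level $Np$ (Proposition \ref{control}). There it is an alternating matrix, so the cup product pairing attached to $b$ has rank at least two.

\subsubsection{Choice of a character}

By condition b, at most two independent functionals $b$ belong to each character of $\Gal(K_{\infty}/K_1)$. Rank two is exactly what is needed to find a single $t$ that separates them.

\section{Background}

Here we fix notation and collect what we need about units and class groups.

\subsection{Iwasawa modules}

\begin{notation}
Let $p \ge 5$ and $N \ge 1$ be such that $p$ generates $(\Z/N\Z)^{\times}$. For $n \ge 1$, set
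$$
m_n = Np^n, \quad \zeta_n = e^{2\pi i/m_n}, \quad K_n = \Q(\zeta_n), \quad \mc{O}_n = \Z[\zeta_n,\tfrac{1}{p}].
$$
Set $\Z_{p,N} = \varprojlim \Z/m_n\Z$, and identify $\mc{G} = \Gal(K_{\infty}/\Q)$ with $\Z_{p,N}^{\times}$. Let $\Gamma = \Gal(K_{\infty}/K_1)$ and $\Lambda = \zp\ps{\Gamma}$. Let $\chi$ be the $p$-adic cyclotomic character and $\eta = (\zeta_n^N)_n$ the standard generator of $\zp(1)$. Let $G_{\infty}$ be the Galois group of the maximal extension of $K_{\infty}$ unramified outside $p$.
\end{notation}

Each $K_n$ has exactly one prime over $p$. Superscripts $\pm$ denote eigenspaces for complex conjugation. We write unit groups and $K$-groups additively after tensoring with $\zp$.

\begin{hypothesis} \label{hyp} \
\begin{enumerate}
\item[a.] The group $X^+$ is finite.
\item[b.] The $\Lambda[\frac{1}{p}]$-module $X[\frac{1}{p}]$ can be generated by two elements.
\end{enumerate}
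\end{hypothesis}

\begin{definition}
Set $\mc{U}_n = \mc{O}_n^{\times} \otimes \zp$ and $Y_n = H^2_{\text{\'et}}(\mc{O}_n,\zp(2))$. Let $\mc{U}$ and $Y$ be their inverse limits under norm and corestriction maps.
\end{definition}

\begin{remark} \label{facts}
We use the following standard facts (see \cite{tate} for part a, and \cite[Chapters VIII, X, XI]{nsw} for the rest).
\begin{enumerate}
\item[a.] There is an isomorphism $K_2(\mc{O}_n) \otimes \zp \cong Y_n$ that is compatible with transfers and takes symbols to cup products. The group $K_2(\mc{O}_n)$ is the kernel of the tame symbols away from $p$ on $K_2(K_n)$.
\item[b.] The Brauer group of $\mc{O}_n$ is trivial, so $Y_n/p^n \cong \Pic(\mc{O}_n) \otimes \mu_{p^n}$. Hence $Y \cong X'(1)$ for the quotient $X' = \varprojlim \Pic(\mc{O}_n) \otimes \zp$ of $X$. By Ferrero and Washington \cite{fw}, $Y$ is finitely generated over $\zp$.
\item[c.] The Galois groups with restricted ramification that occur below have $p$-cohomological dimension at most $2$. Second Iwasawa cohomology therefore commutes with taking coinvariants. In particular, $Y_n$ is the group of $\Gal(K_{\infty}/K_n)$-coinvariants of $Y$.
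\item[d.] We have $\mc{U} = H^1_{\Iw}(K_{\infty},\zp(1))$, whether or not ramification is allowed over $N$. Each even component of $\mc{U}[\frac{1}{p}]$ has rank one.
\end{enumerate}
\end{remark}

\begin{lemma} \label{snake}
Let $\ell \equiv 1 \bmod m_n$ be prime, and let $c \in \mc{U}_n$. Then $(\ell-1)\{\ell,c\}$ lies in $Y_n$. Its image in $\Pic(\mc{O}_n) \otimes \mu_{p^n}$ is
$$
\pm \sum_{\lambda \mid \ell} [\lambda] \otimes \left( \frac{c}{\lambda} \right),
$$
where $(\frac{c}{\lambda})$ is the $p^n$th power residue symbol.
\end{lemma}

\begin{proof}
Set $q = p^n$ and $y = \frac{\ell-1}{q}\{\ell,c\}$. The tame symbols of $y$ away from $p$ are $(\frac{c}{\lambda})^{\pm 1}$ at the primes $\lambda \mid \ell$ and are trivial elsewhere. So $qy \in Y_n$. Its class modulo $q$ is the image of these tame symbols under the snake map for multiplication by $q$ on
$$
0 \to K_2(\mc{O}_n) \to K_2(K_n) \to \bigoplus_{\lambda \nmid p} \mathbb{F}_{\lambda}^{\times} \to 0.
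$$
Compare the \'etale localization sequences for the three terms of $\zp(2) \xrightarrow{q} \zp(2) \to \mu_q^{\otimes 2}$. This identifies the snake map, up to sign, with the Gysin map $\bigoplus H^0(\mathbb{F}_{\lambda},\mu_q) \to H^2(\mc{O}_n,\mu_q^{\otimes 2})$. The latter sends a root of unity $\zeta$ at $\lambda$ to $[\lambda] \otimes \zeta$ (cf.\ \cite[Theorem 6.2]{tate}).
\end{proof}

\subsection{Cyclotomic units}

\begin{definition}
For nonzero $u \in \Z/m_n\Z$, set
$$
c_n(u) = (1-\zeta_n^u)(1-\zeta_n^{-u}) \otimes \tfrac{1}{2} \in K_n^{\times} \otimes \zp.
$$
It lies in $\mc{U}_n^+$ if $p^n \nmid u$. For $v \in \Z_{p,N}$ with $p \nmid v$, set $\bc(v) = (c_n(v))_n \in \mc{U}^+$. Let $\mc{C}$ be the closed $\zp$-span of the $\bc(v)$, and let $\mc{C}_n$ be its image in $\mc{U}_n$.
\end{definition}

We have the distribution relations
\begin{equation} \label{dist}
c_{n+1}(pu) = c_n(u) = \sum_{u' \equiv u \bmod m_n} c_{n+1}(u').
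\end{equation}
They show that $c_n(u) \in \mc{C}_n$ whenever $p^n \nmid u$.

\begin{lemma} \label{index}
Under Hypothesis \ref{hyp}a, a power of $p$ kills $\mc{U}^+/\mc{C}$.
\end{lemma}

\begin{proof}
Let $h_n^+$ be the class number of $K_n^+$. Its $p$-part is bounded in $n$ by hypothesis. By compactness, it suffices to prove that $\varphi(N)h_n^+\mc{U}_n^+ \subseteq \mc{C}_n$.

The element $c_n(N)$ has valuation $1$ at the prime over $p$, so we need only treat global units. By Sinnott \cite{sin}, the real cyclotomic units have index $h_n^+$ times a power of $2$ in the real units. Any cyclotomic unit in $\mc{U}_n^+$ has the form $y + x$, where $y \in \mc{C}_n$ and $x$ is a combination of the $c_n(u)$ with $p^n \mid u$. Then $x \in \Q(\mu_N)^{\times} \otimes \zp$ has trivial valuation at every prime, so its norm to $\Q$ is zero.

For $1 \neq \rho \in \mu_N$, exactly one $p$th root of $\rho$ lies in $\mu_N$, and the others have order divisible by $p$. It follows that $(1-\sigma_p^{-1})x \in \mc{C}_n$, where $\sigma_p$ is the Frobenius at $p$. Since $\sigma_p$ generates $\Gal(\Q(\mu_N)/\Q)$, we obtain $\varphi(N)x = \sum_{\sigma} (1-\sigma)x \in \mc{C}_n$.
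\end{proof}

\begin{notation}
Let $E$ be a finite extension of $\qp$, with valuation ring $R$ and uniformizer $\pi$. Given a continuous character $\nu \colon \mc{G} \to R^{\times}$, let $\mf{a}_n$ be the ideal generated by $p^n$ and the $\nu(\sigma)-1$ for $\sigma \in \Gal(K_{\infty}/K_n)$. Then $\bigcap_n \mf{a}_n = 0$.
\end{notation}

For $c \in \mc{U}_n$ and $g \in G_{\infty}$, write the value at $g$ of the Kummer class of $c$ as $\kappa(c,g)\eta$. The norm relations allow us to define $\gamma \colon \mc{U} \times G_{\infty} \to R$ by
\begin{equation} \label{gamma}
\gamma(\epsilon,g) \equiv \sum_{\sigma \in \Gal(K_n/\Q)} \nu(\sigma) \kappa(\sigma^{-1}\epsilon_n,g) \pmod{\mf{a}_n}.
\end{equation}
It is a continuous homomorphism in each variable.

\begin{lemma} \label{kummer}
Assume Hypothesis \ref{hyp}a. If $\nu$ is even, then $\gamma(\bc(v),\cdot) \neq 0$ for some $v$.
\end{lemma}

\begin{proof}
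After enlarging $E$, the ring $A = R\ps{\mc{G}}[\frac{1}{p}]$ is a finite product of principal ideal domains. The kernel of $\nu \colon A \to E$ is generated by a nonzerodivisor $x$. Let $S$ be the set of places dividing $Np\infty$, and let $A^{\iota}$ be $A$ with Galois elements acting by their inverses.

By Shapiro's lemma, $\mc{U} \otimes_{\zp} E = H^1(G_{\Q,S},A^{\iota}(1))$. The quotient of this group by $x$ injects into $H^1(G_{\Q,S},E(\nu^{-1}\chi))$, and it is nonzero by Remark \ref{facts}d. The character $\nu^{-1}\chi$ of the abelian group $\mc{G}$ is odd, hence nontrivial. Restriction to $K_{\infty}$ is therefore injective on the last cohomology group.

The composite of these maps sends $\epsilon$ to $\gamma(\epsilon,\cdot)\eta$, so $\gamma \neq 0$. Since $\nu$ is even, $\gamma$ kills $\mc{U}^-$. Lemma \ref{index} now shows that $\gamma$ does not kill $\mc{C}$.
\end{proof}

\subsection{Cup products}

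Let $x \in \Hom(G_{\infty},\zp(1))$ and $\epsilon \in \mc{U}$. Modulo $p^j$, the homomorphism $x$ comes from a class over $K_n$ for large $n$, and any two such classes agree over a higher layer. The projection formula then gives a cup product $x \cup \epsilon \in Y$. It is bilinear and $\mc{G}$-equivariant. If $x$ is the Kummer class of $c \in \mc{U}_n$, then $x \cup \epsilon$ has image $\{c,\epsilon_n\}$ in $Y_n$.

\begin{definition}
Set $\mc{V} = H^1_{\text{\'et}}(\mc{O}_1,\zp)$. For $t \in \mc{V}$ and $\epsilon \in \mc{U}$, set
$$
\langle t,\epsilon \rangle = (t|_{G_{\infty}} \otimes \eta) \cup \epsilon \in Y.
$$
\end{definition}

This is the usual cup product of $t$ with $\epsilon \otimes \eta \in H^1_{\Iw}(K_{\infty},\zp(2))$. We have $\sigma\langle t,\epsilon \rangle = \chi(\sigma)\langle \sigma t,\sigma\epsilon \rangle$ for $\sigma \in \mc{G}$. As $\Gamma$ fixes $\mc{V}$, the group $\langle t,\mc{U} \rangle$ is a $\Lambda$-submodule of $Y$.

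For $u \in \Z_{p,N}$ with $p \nmid u$, let $t_u \in \mc{V}$ be the corestriction of $\bc(u) \otimes \eta^{\otimes -1} \in H^1_{\Iw}(K_{\infty},\zp)$, as in Soul\'e's construction. On $G_{\infty}$, we then have
\begin{equation} \label{soule}
t_u \otimes \eta \equiv \sum_d d^{-1} c_n(du) \pmod{p^n},
\end{equation}
where $d$ runs over the classes modulo $m_n$ that are $1$ modulo $m_1$.

\section{Geometric study}

This section proves two relations among Steinberg symbols of cyclotomic units. Both come from a modular symbol on a two-dimensional torus. The construction, its rigidity, and its Hecke relation are due to Sharifi and Venkatesh \cite{sv}; see \cite{sh26} for the formulation as a modular symbol and \cite{lw} for compatibility between levels. We give the short proofs in the form we need.

\subsection{A modular symbol on a torus}

Let $L$ be a free abelian group of rank two and $T_L = \Spec \Q[L]$. Write $z^e$ for the function attached to $e \in L$. For $e \neq 0$, set
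$$
g_e = (1-z^e)(1-z^{-e}) \otimes \tfrac{1}{2} \in \Q(T_L)^{\times} \otimes \zp.
$$
Let $[2]_*$ be the transfer along the squaring map of $T_L$.

\begin{definition}
Let $\mc{K}(L)$ be the $[2]_*$-fixed part of $K_2(\Q(T_L)) \otimes \zp$, modulo the span of $\{z^e,z^f\}$ for a basis $(e,f)$ of $L$.
\end{definition}

\begin{lemma} \label{rigid}
An element of $\mc{K}(L)$ is determined by its tame symbols along the curves in $T_L$.
\end{lemma}

\begin{proof}
After tensoring with $\zp$, the kernel of the tame symbols is the direct sum of $K_2(\Q)$, of $\Q^{\times} \otimes L$, and of the span of $\{z^e,z^f\}$. The operator $[2]_*$ acts on these summands by $4$, $2$, and $1$. Since $p \ge 5$, its fixed part is the last one.
\end{proof}

Let $r$ be a line in $L \otimes \Q$. Choose a primitive vector $e$ on $r$, and complete it to a basis $(e,f)$. Let $Z_r$ be the subtorus $z^e = 1$, and let $\partial_r$ be the pair $(Z_r,g_f|_{Z_r})$. It does not depend on the choices.

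The symbol $\{g_e,g_f\}$ is fixed by $[2]_*$, by the projection formula applied to one coordinate at a time. Its tame symbol is $\partial_{\Q e} - \partial_{\Q f}$. Call two lines \emph{adjacent} if their primitive vectors form a basis. Any two lines are joined by a chain of adjacent ones, so Lemma \ref{rigid} justifies the following.

\begin{definition}
For lines $r$ and $s$, let $\Theta_L(r,s) \in \mc{K}(L)$ be the unique element with tame symbol $\partial_r - \partial_s$. It is the sum of the symbols $\{g_e,g_f\}$ along any chain from $r$ to $s$.
\end{definition}

A sublattice $L' \subseteq L$ of finite index gives an isogeny $T_L \to T_{L'}$. Transfer along it commutes with $[2]_*$. So does pullback if the index is odd.

\begin{lemma} \label{identities} \
\begin{enumerate}
\item[a.] If $L'$ has index $p$ in $L$, then the transfer of $\Theta_L(r,s)$ is $\Theta_{L'}(r,s)$.
\item[b.] Let $\ell$ be an odd prime. After pullback to $T_L$, we have
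$$
\sum_{[L:L'] = \ell} \Theta_{L'}(r,s) = \ell\,\Theta_L(r,s) + \Theta_{\ell L}(r,s).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We compare the contributions of $r$ to the tame symbols; those of $s$ are treated in the same way.

For part a, the isogeny maps $Z_r$ onto the corresponding subtorus of $T_{L'}$. In suitable coordinates this map is $w \mapsto w^d$ with $d \in \{1,p\}$. The norm of $(1-w)(1-w^{-1})$ is $(1-w^d)(1-w^{-d})$, as required.

For part b, take a basis $(e,f)$ with $r = \Q e$. The sublattices of index $\ell$ are
$$
L_{\infty} = \langle e,\ell f \rangle \quad \text{and} \quad L_j = \langle \ell e,f+je \rangle \quad (0 \le j < \ell).
$$
On the curve $z^e = 1$, both sides have tame symbol $g_{\ell f} + \ell g_f$. On the locus where $z^e$ is a primitive $\ell$th root of unity, the left side gives $\sum_j g_{f+je}$. There this equals $g_{\ell f}$, which is what the right side gives.
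\end{proof}

\subsection{Specialization}

\begin{definition} \
\begin{enumerate}
\item[a.] A \emph{point of level $n$} is a homomorphism $\alpha \colon L \to \Z/m_n\Z$ that is nonzero modulo $p$. We view it as the $K_n$-point of $T_L$ given by $z^e \mapsto \zeta_n^{\alpha(e)}$.
\item[b.] A line is \emph{good} for $\alpha$ if $p^n \nmid \alpha(e)$ for its primitive vectors $e$.
\item[c.] A pair $(u,v) \in (\Z/m_n\Z)^2$ is \emph{admissible} if neither entry is divisible by $p^n$ and at least one is prime to $p$.
\item[d.] Let $W_n \subseteq Y_n$ be the span of the $\{c_n(u),c_n(v)\}$ for admissible $(u,v)$.
\end{enumerate}
\end{definition}

If $r$ and $s$ are good, then $\alpha$ lies on neither $Z_r$ nor $Z_s$. By the Gersten resolution, $\Theta_L(r,s)$ comes from $K_2$ of the local ring at $\alpha$. It thus has a value $\Theta_L(r,s)(\alpha)$ in $K_2(K_n) \otimes \zp$. This is well defined because symbols of two roots of unity vanish in that group.

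\begin{lemma} \label{chain}
Any two good lines $r$ and $s$ are joined by a chain of adjacent good lines. If $w_0, \ldots, w_k$ are primitive vectors on the lines of such a chain, then
$$
\Theta_L(r,s)(\alpha) = \sum_{i=1}^k \{c_n(\alpha(w_{i-1})),c_n(\alpha(w_i))\} \in W_n.
$$
\end{lemma}

\begin{proof}
Start with any chain. Suppose that $w_i$ spans a line that is not good. Then $p \mid \alpha(w_i)$, so $\alpha(w_{i-1})$ is prime to $p$. We have $\pm w_{i+1} = w_{i-1} + aw_i$ for some $a \in \Z$. Replace $w_i$ by the vectors $w_{i-1} + jw_i$ with $j$ between $0$ and $a$, omitting repeated lines. Consecutive ones form bases, and $\alpha$ is prime to $p$ on all of them. This proves the first claim. The formula follows, and its pairs are admissible because $\alpha$ is nonzero modulo $p$.
\end{proof}

For a point $\alpha$ of level $n \ge 2$, let $L^{\flat}$ be the kernel of $\alpha$ modulo $p$. Define
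$$
\alpha^{\flat} = p^{-1}\alpha \colon L^{\flat} \to \Z/m_{n-1}\Z.
$$
This is a point of level $n-1$, and it is the image of $\alpha$ in $T_{L^{\flat}}$.

\begin{proposition} \label{corestrict}
Let $\alpha$ have level $n \ge 2$. Let $(e,f)$ be a basis of $L$ with $\alpha(e)$ and $\alpha(f)$ prime to $p$. Then $\Q e$ and $\Q f$ are good for $\alpha^{\flat}$, and
$$
\cor_{K_n/K_{n-1}} \{c_n(\alpha(e)),c_n(\alpha(f))\} = \Theta_{L^{\flat}}(\Q e,\Q f)(\alpha^{\flat}).
$$
\end{proposition}

\begin{proof}
The vectors $pe$ and $pf$ are primitive in $L^{\flat}$, and $\alpha^{\flat}$ is prime to $p$ on both. The geometric fiber of $T_L \to T_{L^{\flat}}$ over $\alpha^{\flat}$ consists of the $p$ points $(1+jm_{n-1})\alpha$. These are permuted simply transitively by $\Gal(K_n/K_{n-1})$, so the fiber is $\Spec K_n$. The symbol $\{g_e,g_f\}$ is regular along it. Now apply Lemma \ref{identities}a and base change for transfers along a finite \'etale map.
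\end{proof}

\begin{proposition} \label{winding}
Let $\ell \equiv 1 \bmod m_n$ be prime, and let $v \in \Z/m_n\Z$ be prime to $p$. Then
$$
(\ell-1)\{\ell,c_n(v)\} \in W_n.
$$
\end{proposition}

\begin{proof}
Take a basis $(e,f)$ of $L$, and define $\alpha$ by $\alpha(e) = 0$ and $\alpha(f) = v$. With $L_j$ as in the proof of Lemma \ref{identities}, set
$$
\Theta_j = \Theta_{L_j}(\Q(f+je),\Q f) \quad (0 \le j < \ell).
$$
The primitive vectors in $L_j$ of these two lines are $f+je$ and one of $f$ and $\ell f$. The value of $\alpha$ on each is $v$. So $\Theta_j$ is regular at $\alpha$, and $\Theta_j(\alpha) \in W_n$ by Lemma \ref{chain}.

For the lines $\Q e$ and $\Q f$, Lemma \ref{identities}b reads
$$
\{g_e,g_{\ell f}\} + \sum_{j=0}^{\ell-1} \bigl( \{g_{\ell e},g_{f+je}\} + \Theta_j \bigr) = \ell\{g_e,g_f\} + \{g_{\ell e},g_{\ell f}\}.
$$
Apply the specialization map along the curve $z^e = 1$ for the uniformizer $1-z^e$. It replaces each entry of a symbol by its leading coefficient, and it is ordinary restriction on regular elements. It kills $\{z^e,z^f\}$. It sends $g_e$ to $0$, $g_{\ell e}$ to $\ell$, and $g_{f+je}$ to $g_f$. On this curve we therefore have
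$$
\sum_j \Theta_j = \{\ell,g_{\ell f}\} - \ell\{\ell,g_f\}.
$$
Evaluate at $z^f = \zeta_n^v$. Since $\zeta_n^{\ell} = \zeta_n$, we get $\sum_j \Theta_j(\alpha) = (1-\ell)\{\ell,c_n(v)\}$.
\end{proof}

\section{Cohomological study}

Throughout this section we assume Hypothesis \ref{hyp}a. We fix a nonzero $\zp$-linear map $b \colon Y \to R$ and a character $\nu$ of $\mc{G}$ such that $b(\sigma y) = \nu(\sigma)b(y)$ for all $\sigma$ and $y$. Our goal is the following.

\begin{theorem} \label{ranktwo}
The bilinear form $(t,\epsilon) \mapsto b\langle t,\epsilon \rangle$ on $\mc{V} \times \mc{U}$ has rank at least two over $E$.
\end{theorem}

The group $Y^- = (X')^+(1)$ is finite, so $\nu$ is even. By Remark \ref{facts}c, the map $b$ induces maps $b_n \colon Y_n \to R/\mf{a}_n$. They kill $p^nY_n$ and are compatible with corestriction.

\subsection{Nonvanishing in the tower}

\begin{definition}
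For $u \in \Z/m_n\Z$ with $p^n \nmid u$ and $v \in \Z_{p,N}$ with $p \nmid v$, set
$$
\phi_n(u,v) = b(c_n(u) \cup \bc(v)) \in R.
$$
\end{definition}

From equivariance, \eqref{dist}, and the projection formula, we have
\begin{gather}
\phi_n(du,dv) = \nu(d)\phi_n(u,v) \quad (d \in \Z_{p,N}^{\times}), \label{homog} \\
\phi_{n+1}(pu,v) = \phi_n(u,v) = \sum_{u' \equiv u \bmod m_n} \phi_{n+1}(u',v), \label{phidist} \\
\phi_n(u,v) \equiv b_n\{c_n(u),c_n(v)\} \pmod{\mf{a}_n}. \label{phisymb}
\end{gather}

\begin{proposition} \label{nonzero}
Some $\phi_n(u,v)$ is nonzero.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{phisymb} and the antisymmetry of symbols, $b_n(W_n) = 0$ for all $n$. Define $\beta \colon G_{\infty} \to R$ by $\beta(g) = b(\bar{g} \otimes \eta)$, where $\bar{g}$ is the image of $g$ in $X'$. This is a nonzero homomorphism. By Lemma \ref{kummer}, we may choose $v$ with $\gamma(\bc(v),\cdot) \neq 0$. A group is not the union of two proper subgroups, so there is a $g \in G_{\infty}$ with
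$$
\beta(g)\gamma(\bc(v),g) \neq 0.
$$

Fix $n$. Consider the compositum of the Hilbert class field of $K_n$ and the extension generated by $p^n$th roots of all elements of $\mc{O}_n^{\times}$. By Chebotarev's theorem, some prime $\lambda$ of $K_n$ lying over a rational prime $\ell \equiv 1 \bmod m_n$ has Frobenius equal to $g$ on this field. Set $c = c_n(v)$. With $\sigma$ running over $\Gal(K_n/\Q)$, we have
$$
\sum_{\sigma} [\sigma\lambda] \otimes \left( \frac{c}{\sigma\lambda} \right)
= \sum_{\sigma} \sigma \left( [\lambda] \otimes \left( \frac{\sigma^{-1}c}{\lambda} \right) \right)
= \sum_{\sigma} \kappa(\sigma^{-1}c,g) \, \sigma\bigl( [\lambda] \otimes \zeta_n^N \bigr).
$$
By \eqref{gamma}, the map $b_n$ sends this element to $\beta(g)\gamma(\bc(v),g)$ modulo $\mf{a}_n$. On the other hand, Lemma \ref{snake} and Proposition \ref{winding} show that it lies in the image of $W_n$. So $\beta(g)\gamma(\bc(v),g) \in \mf{a}_n$ for every $n$, a contradiction.
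\end{proof}

\subsection{Descent to the first layer}

Let $\pi^a$ generate the ideal spanned by all of the $\phi_n(u,v)$. Let $\bar{\phi}_n$ be the reduction of $\pi^{-a}\phi_n$ modulo $\pi$. The character $\nu$ is trivial modulo $\pi$ on the pro-$p$ group $\Gamma$. By \eqref{homog}, the value $\bar{\phi}_n(u,v)$ therefore depends only on $v$ modulo $m_n$.

\begin{lemma} \label{symbols}
There are elements $[u:v]_n \in R/\pi$, indexed by the admissible pairs modulo $m_n$ for $n \ge 1$, with the following properties.
\begin{enumerate}
\item[a.] We have $[u:v]_n = -[v:u]_n$. If $p \nmid v$, then $[u:v]_n = \bar{\phi}_n(u,v)$.
\item[b.] We have $[du:dv]_n = [u:v]_n$ for $d \equiv 1 \bmod m_1$.
\item[c.] For $M \ge n$, we have $[u:v]_n = \sum [u':v']_M$. Here $(u',v')$ runs over any set of representatives for the lifts of $(u,v)$ modulo $m_M$, taken up to scalars $d \equiv 1 \bmod m_n$.
\item[d.] If $\mf{a}_n \subseteq \pi^{a+1}R$, then $b_n\{c_n(u),c_n(v)\} \equiv \pi^a[u:v]_n \bmod \pi^{a+1}$.
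\end{enumerate}
\end{lemma}

\begin{proof}
First consider $\bar{\phi}_n(u,v)$ on the pairs with $p \nmid v$. It satisfies b by \eqref{homog} and d by \eqref{phisymb}. The scalars in c permute the lifts of $v$ simply transitively. We may thus fix $v'$ and let $u'$ run over all lifts of $u$, and c follows from \eqref{phidist}.

In the same way, $-\bar{\phi}_n(v,u)$ satisfies b, c, and d on the pairs with $p \nmid u$. Where both functions are defined, they agree for large $n$ by d, and then for all $n$ by c. We take $[u:v]_n$ to be whichever is defined.
\end{proof}

\begin{proposition} \label{control}
Some $[u:v]_1$ is nonzero.
\end{proposition}

\begin{proof}
By the choice of $a$, some $[u:v]_n$ is nonzero. It therefore suffices to show that, for $n \ge 2$, each $[u:v]_n$ is a sum of symbols of level $n-1$. If $p$ divides $u$ or $v$, this follows from \eqref{phidist} and antisymmetry.

Suppose that $u$ and $v$ are prime to $p$. Choose a basis $(e,f)$ of $L$, and define $\alpha$ of level $n$ by $\alpha(e) = u$ and $\alpha(f) = v$. By Lemma \ref{chain}, there is a chain in $L^{\flat}$ from $\Q e$ to $\Q f$ that is good for $\alpha^{\flat}$. Let $w_0, \ldots, w_k$ be primitive vectors on its lines.

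Fix $M > n$ with $\mf{a}_{M-1} \subseteq \pi^{a+1}R$. Let $\alpha'$ be a lift of $\alpha$ to level $M$. It has the same kernel $L^{\flat}$ modulo $p$, and $(\alpha')^{\flat}$ lifts $\alpha^{\flat}$. So our chain is also good for $(\alpha')^{\flat}$. Apply $b_{M-1}$ to Proposition \ref{corestrict}, and use Lemmas \ref{chain} and \ref{symbols}d. This gives
\begin{equation} \label{highlevel}
[\alpha'(e):\alpha'(f)]_M = \sum_{i=1}^k [(\alpha')^{\flat}(w_{i-1}):(\alpha')^{\flat}(w_i)]_{M-1}.
\end{equation}

Now choose a basis $(e_1,e_2)$ of $L$ such that $(e_1,pe_2)$ is a basis of $L^{\flat}$. Let $\alpha'$ run over the lifts of $\alpha$ that take one fixed value on $e_2$. Since $p \nmid \alpha(e_2)$, these represent the lifts of $\alpha$ up to scalars congruent to $1$ modulo $m_n$.

The value $(\alpha')^{\flat}(pe_2)$ is then fixed and prime to $p$. The value $(\alpha')^{\flat}(e_1) = \alpha'(e_1)/p$ runs once through the lifts of $\alpha^{\flat}(e_1)$ modulo $m_{M-1}$. Hence the $(\alpha')^{\flat}$ represent the lifts of $\alpha^{\flat}$ to level $M-1$ up to scalars congruent to $1$ modulo $m_{n-1}$. Summing \eqref{highlevel} over $\alpha'$ and applying Lemma \ref{symbols}c to each term, we obtain
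$$
[u:v]_n = \sum_{i=1}^k [\alpha^{\flat}(w_{i-1}):\alpha^{\flat}(w_i)]_{n-1}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ranktwo}]
Let $u, v \in \Z_{p,N}$ be prime to $p$. Take $n$ with $p^n \in \pi^{a+1}R$. By \eqref{soule} and \eqref{phidist}, we have
$$
b\langle t_u,\bc(v) \rangle \equiv \sum_d d^{-1}\phi_n(du,v) \equiv \sum_d \phi_n(du,v) = \phi_1(u,v) \pmod{\pi^{a+1}}.
$$
The second congruence holds because $d \equiv 1 \bmod p$ and $\pi^a$ divides each $\phi_n(du,v)$.

So the matrix with entries $\pi^{-a}b\langle t_u,\bc(v) \rangle$ is integral and reduces to $([u:v]_1)$. The latter matrix is antisymmetric by Lemma \ref{symbols}a and nonzero by Proposition \ref{control}. Since $p$ is odd, it has a nonzero $2 \times 2$ minor, and hence so does the former.
\end{proof}

\section{Global study}

We now assume both parts of Hypothesis \ref{hyp}. We first find a $\zp^2$-extension of $K_1$ over which second cohomology is pseudo-null, and then we pass to larger extensions.

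\subsection{Choice of a character}

The following is a well-known fact about locally linearly dependent operators (cf.\ \cite{bs}).

\begin{lemma} \label{linalg}
Let $A, B \colon V \to V'$ be linear maps over an infinite field, with $V$ finite dimensional and $A$ of rank at least two. If $Ax$ and $Bx$ are linearly dependent for every $x \in V$, then $B$ is a multiple of $A$.
\end{lemma}

\begin{proof}
Fix $x$ with $Ax \neq 0$, and write $Bx = \lambda Ax$. The vectors $y$ for which $Ax$ and $Ay$ are independent form a nonempty Zariski open set. For such a $y$, write $By = \mu Ay$. The dependence of $A(x+y)$ and $B(x+y)$ forces $\mu = \lambda$. So $B - \lambda A$ vanishes on a dense set.
\end{proof}

\begin{proposition} \label{goodt}
There exists $t \in \mc{V}$, nonzero on $G_{\infty}$, such that $\langle t,\mc{U} \rangle$ has finite index in $Y$.
\end{proposition}

\begin{proof}
Choose $E$ to contain all eigenvalues of $\mc{G}$ on the finite dimensional space $\Hom_{\zp}(Y,E)$. Let $B_1, \ldots, B_k$ be the nonzero eigenspaces of $\Gamma$ in it. Since $Y$ is a twist of a quotient of $X$, Hypothesis \ref{hyp}b gives $\dim B_i \le 2$.

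The annihilator of $\langle t,\mc{U} \rangle$ in $\Hom_{\zp}(Y,E)$ is $\Gamma$-stable. If it is nonzero, it meets some $B_i$ nontrivially. For $b \in B_i$, define
$$
A_b \colon \mc{V} \otimes_{\zp} E \to \Hom_{\zp}(\mc{U},E), \qquad A_b(t) = b\langle t,\cdot \rangle.
$$
We need a $t$ for which $b \mapsto A_b(t)$ is injective on each $B_i$. For each $i$ this is a Zariski open condition on $t$. The lattice $\mc{V}$ is Zariski dense, and nonvanishing on $G_{\infty}$ is a nonempty open condition because $\mc{V}$ has rank at least $3$. It therefore suffices to show that the condition for each single $i$ is nonempty.

The kernel of $b \mapsto A_b$ on $B_i$ is $\mc{G}$-stable. By Theorem \ref{ranktwo} it contains no eigenvector of $\mc{G}$, so it is zero. This settles the case $\dim B_i = 1$. If $\dim B_i = 2$, choose a basis $b, b'$ in which $b$ is an eigenvector of $\mc{G}$. Then $A_b$ has rank at least two, and $A_{b'}$ is not a multiple of it. Lemma \ref{linalg} provides a $t$ with $A_b(t)$ and $A_{b'}(t)$ independent.
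\end{proof}

\subsection{Pseudo-nullity}

For a $\zp^d$-extension $F_{\infty}/F$ containing $K_{\infty}$, set
$$
Y(F_{\infty}) = \varprojlim_{F'} H^2_{\text{\'et}}(\mc{O}_{F'}[\tfrac{1}{p}],\zp(2)),
$$
with $F'$ running over the finite subextensions. A finitely generated module over $\zp\ps{\Gal(F_{\infty}/F)}$ is pseudo-null exactly when its Krull dimension is at most $d-1$. This dimension does not change if $F$ is replaced by a finite subextension.

\begin{proposition} \label{plane}
There is a $\zp^2$-extension $M$ of $K_1$ containing $K_{\infty}$ such that $Y(M)$ is pseudo-null.
\end{proposition}

\begin{proof}
Take $t$ as in Proposition \ref{goodt}, and let $M$ be the compositum of $K_{\infty}$ and the field cut out by $t$. Let $\tau$ generate $\Gal(M/K_{\infty})$, and set $s = \tau - 1$. Choose $t' \colon \Gal(M/K_1) \to \zp$ with $t'(\tau) = 1$. On $G_{\infty}$ we have $t = t(\tau)t'$, so $\langle t',\mc{U} \rangle$ also has finite index in $Y$.

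Multiplication by $s$ on $\zp\ps{\Gal(M/K_1)}$ gives an exact sequence
$$
H^1_{\Iw}(K_{\infty},\zp(2)) \xrightarrow{\delta} Y(M) \xrightarrow{s} Y(M) \to Y \to 0.
$$
The composite of $\delta$ with $Y(M) \to Y$ is the connecting map for the coefficients modulo $s^2$. Up to sign, it is the cup product with $t'$. Hence the $s$-torsion submodule $Y(M)[s]$ maps onto a subgroup of finite index in $Y = Y(M)/sY(M)$.

Since $Y$ is finitely generated over $\zp$, the module $Y(M)$ is finitely generated over $\zp\ps{s}$. Its rank over this ring is
$$
\rank_{\zp} Y(M)/sY(M) - \rank_{\zp} Y(M)[s] \le 0.
$$
So $Y(M)$ is $\zp\ps{s}$-torsion, and its dimension is at most $1$.
\end{proof}

\begin{theorem} \label{main}
Assume Hypothesis \ref{hyp}. Let $n \ge 1$, and let $F$ be a number field with $K_n \subseteq F \subseteq \tilde{K}_n$. Then $X(\tilde{F})$ is pseudo-null.
\end{theorem}

\begin{proof}
Let $d$ and $d'$ be the $\zp$-ranks of $\Gal(\tilde{K}_n/K_n)$ and $\tilde{\Gamma} = \Gal(\tilde{F}/F)$. With $M$ as in Proposition \ref{plane}, we have $M \subseteq \tilde{K}_n \subseteq \tilde{F}$.

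By Remark \ref{facts}c, $Y(M)$ is the quotient of $Y(\tilde{K}_n)$ by $d-2$ elements of the maximal ideal. So $\dim Y(\tilde{K}_n) \le d-1$. In the same way, $Y(\tilde{K}_n)$ is the quotient of $Y(\tilde{F})$ by $d'-d$ elements, so $\dim Y(\tilde{F}) \le d'-1$. Thus $Y(\tilde{F})$ is pseudo-null.

Let $X'(\tilde{F})$ be the inverse limit of the $p$-parts of the groups $\Pic(\mc{O}_{F'}[\frac{1}{p}])$. Kummer theory embeds $X'(\tilde{F})(1)$ in $Y(\tilde{F})$, so $X'(\tilde{F})$ is pseudo-null. The kernel of $X(\tilde{F}) \to X'(\tilde{F})$ is a quotient of
$$
\bigoplus_{v \mid p} \zp\ps{\tilde{\Gamma}/\tilde{\Gamma}_v},
$$
where $\tilde{\Gamma}_v$ is the decomposition group at the prime $v$ of $F$. The field $K_n$ has one prime over $p$ and a finite class group, so the inertia group at that prime is open in $\Gal(\tilde{K}_n/K_n)$. Each $\tilde{\Gamma}_v$ therefore has rank at least $d \ge 2$, and the displayed module is pseudo-null as well.
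\end{proof}

\section{Test case} \label{test}

We close by specializing the hypotheses to $N = 1$ and recording where the argument stops.

Let $N = 1$, and assume Hypothesis \ref{hyp}a. Each even eigenspace of the $p$-ramified Iwasawa module is then generated up to finite index by local units. By reflection, each odd eigenspace of $X[\frac{1}{p}]$ is cyclic \cite[Chapters 13 and 15]{wash}. Hypothesis \ref{hyp}b thus says that no three of the Iwasawa series attached to the irregular indices of $p$ have a common zero. It is automatic when the index of irregularity is at most two, whatever the multiplicities of the zeros and the value of $h_1^+$.

\begin{remark}
Hypothesis \ref{hyp}b enters only through Lemma \ref{linalg}, which has no analogue for three maps of rank two. On a three-dimensional space, the alternating forms
$$
\psi_1 = x_2 \wedge x_3, \quad \psi_2 = x_3 \wedge x_1, \quad \psi_3 = x_1 \wedge x_2
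$$
are linearly independent, yet $\sum_i x_i(t)\psi_i(t,\cdot) = 0$ for every $t$. Removing the hypothesis by this method would require lower bounds on ranks that grow with the number of common zeros.
\end{remark}

\begin{remark}
Our cup products pair real cyclotomic units with their twists, and they lie in $Y^+$. They say nothing about $Y^-$, which is infinite if Hypothesis \ref{hyp}a fails. The group $Y^-$ is also infinite when $K_1^+$ has several primes over $p$, because of the Brauer group. This is the main reason for our restriction on $N$.
\end{remark}

\end{document}
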